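\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{maincorollary*}{Main Corollary}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ms}{SS}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Lagrangian embeddings without small discs]{Loopspace homology and
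Lagrangian embeddings without small discs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $N$ be a closed manifold with virtually abelian fundamental group, and
suppose that the mod $2$ homology of the based loopspace of its universal cover
grows polynomially. Every compact homogeneous space is an example. We find a
constant $C$ with two properties. A closed connected Lagrangian $L$ in the unit
disc cotangent bundle of $N$ either bounds a disc of area in $(0,C]$, or
projects to $N$ as a finite covering up to homotopy. If the Liouville periods of
$L$ lie in $\theta\Z$ with $\theta>C$, then $L$ is exact. Nothing is assumed about
the topology, orientability, homology class or Maslov class of $L$.

The proof turns a sequence of counterexamples into a local system on $N$, and
uses central elements of the loopspace homology to show that the Liouville class
can be detected at a single point of $N$, where it vanishes.
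\end{abstract}

\maketitle

\section{Introduction}

Let $N^n$ be a closed connected Riemannian manifold, and let $DT^*N$ be its open
unit disc cotangent bundle, with canonical $1$-form $\lambda$. We look for
restrictions on closed connected Lagrangian submanifolds $L\subset DT^*N$ which
are \emph{not assumed to be exact}. Write $p\co L\to N$ for the projection.

For exact $L$ the homotopy type is understood. Building on Viterbo's transfer map
\cite{Viterbo}, Ritter \cite{Ritter} showed that $\pi_2(L)\to\pi_2(N)$ has finite
index, under a finiteness assumption on $N$ and with no condition on the Maslov
class. After the work of Fukaya--Seidel--Smith \cite{FSS} and Nadler \cite{Nadler},
it was proved by Abouzaid \cite{Abouzaid} and Kragh \cite{Kragh} that $p$ is
always a homotopy equivalence.

Without exactness all of this fails, as the tori in a Darboux ball show. However,
those tori bound small discs. Lagrangians often arrive in a cotangent bundle by
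way of a Weinstein neighbourhood in some larger symplectic manifold. They then have
no reason to be exact, but the areas of their discs may be multiples of a number
which is large compared with the size of the neighbourhood. We will show that
this is enough, for manifolds satisfying the following assumption.

\medskip
\noindent\textbf{(A)} \emph{The group $\pi_1(N)$ has an abelian subgroup of finite
index, and $\sum_{i\le m}\dim H_i(\Omega\widetilde N;\F)$ is bounded by a polynomial
in $m$.}
\medskip

This holds for spheres, projective spaces, flat manifolds, compact Lie groups,
their homogeneous spaces and biquotients, and all products of these.

\begin{maintheorem*}
If $N$ satisfies \textnormal{(A)}, then there is a constant $C$ such that the
following hold for every closed connected Lagrangian $L\subset DT^*N$.
\begin{enumerate}
\item If all periods of $\lambda|_L$ lie in $\theta\Z$ for some $\theta>C$, then
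$L$ is exact.
\item If no disc with boundary on $L$ has area in $(0,C]$, then
$p_*\co\pi_1(L)\to\pi_1(N)$ is injective with image of finite index, and
$p_*\co\pi_m(L)\to\pi_m(N)$ is an isomorphism for all $m\geq 2$. If in addition
$\pi_1(N)$ is abelian, then $L$ is the translate of an exact Lagrangian by a closed
$1$-form, and $p$ is a homotopy equivalence.
\end{enumerate}
\end{maintheorem*}

Thus a Lagrangian in $DT^*S^n$ without small discs is a homotopy sphere, and one in
$DT^*T^n$ is a homotopy torus. Finite coverings do occur in (2): on the torus
covering a flat Klein bottle, take the graph of a constant $1$-form which changes
sign under the deck transformation. The conclusion of (1) cannot be improved to
Hamiltonian isotopy to the zero section, since the base of the recent
counterexample \cite{OpenAI} to the nearby Lagrangian conjecture is a product of spheres.

For Lagrangians in arbitrary symplectic manifolds we deduce:

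\begin{maincorollary*}
Let $L$ be a closed connected Lagrangian in a symplectic manifold $(X,\omega)$.
Suppose that $L$ satisfies \textnormal{(A)} and that $\omega(\pi_2(X,L))$ is discrete.
Then $L$ has a Weinstein neighbourhood $W$ such that, for every symplectomorphism
$\varphi$ of $X$ with $\varphi(L)\subset W$, the projection $\varphi(L)\to L$ is a
homotopy equivalence followed by a finite covering.

If moreover $\omega(H_2(X,L;\Z))$ is discrete and $H_1(L;\R)\to H_1(X;\R)$ is zero,
then $W$ can be chosen so that $\varphi(L)$ is exact in $W$. In particular
$\varphi(L)$ meets $L$.
\end{maincorollary*}

Uniform bounds on minimal disc areas have been studied since Cieliebak and Mohnke
\cite{CM} introduced the Lagrangian capacity; see \cite{FL} for recent
computations. Zhou \cite{Zhou} constructed a truncated Viterbo transfer and used
it to bound the minimal area of \emph{aspherical} Lagrangians in domains with a
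higher dilation. Bro\'ci\'c and Cant \cite{BC} proved (1) for $N=T^n$, again for
aspherical $L$. The question answered by the Main Corollary was raised by Atallah,
Chass\'e, Leclercq and Shelukhin \cite{ACLS}. They proved exactness for a list of
diffeomorphism types, and showed that a rationality assumption is needed. We
emphasize that the Main Theorem puts no condition on $L$ other than the one on areas.

The result has limits. The constant $C$ is not explicit, the small disc in (2)
is not shown to be holomorphic, and we do not know whether (A) can be dropped.
By Mohnke's construction \cite{Mohnke}, proving (1) for all $N$ would prove Arnold's
chord conjecture for all cosphere bundles.

The idea of the proof is as follows. Suppose that there are Lagrangians $L_j$
with period groups $\theta_j\Z$, where $\theta_j\to\infty$. Each $L_j$ is quantized by a
sheaf $G_j$ on $N\times\R/\theta_j\Z$ whose endomorphism ring is $H^*(L_j)$. Since $L_j$
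lies in the unit disc bundle, $G_j$ varies in a Lipschitz way along $N$. So if we
discard bounded errors, the sequence $(G_j)$ becomes a \emph{local system} $\cG$ on
$N$. The classes $[\lambda|_{L_j}]/\theta_j$ define an endomorphism $\alpha$ of $\cG$.
It vanishes at each point of $N$, because there $G_j$ is a barcode, and the bars
can be lifted from the circle to the line.

This is not yet a contradiction, as the stalks of $\cG$ are unbounded complexes.
But (A) provides finitely many central elements over which $H_*(\Omega N)$ is
finite, and these satisfy polynomial equations on $\cG$ because $L_j$ is compact.
That is enough to run an Eilenberg--Moore argument, which shows that
$[\lambda|_{L_j}]/\theta_j$ vanishes mod $2$ on the homotopy fibre of $p$. For simply
connected $N$ this is absurd. A monodromy argument deals with infinite
fundamental groups, and Dirichlet's approximation theorem reduces (2) to (1).

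Several ingredients are borrowed. The sheaves $G_j$ come from Guillermou's doubling
construction \cite{Guillermou}, which Asano and Ike \cite{AI} adapted to rational
Lagrangians. Lipschitz estimates along the base were used by Guillermou and Vichery
\cite{GV} for exact Lagrangians over homogeneous spaces. The use of Hochschild
classes to build a finite bimodule out of the diagonal is familiar from the
theory of complete intersections, see \cite{BGS}.

The paper is organized as follows. In section \ref{SectionQuantization} we quantize a
single Lagrangian, and in section \ref{SectionLimit} we construct the local system
$\cG$. Section \ref{SectionCentral} is purely topological and contains the
Eilenberg--Moore argument. We prove the Main Theorem in section \ref{SectionTheorem}
and the Main Corollary in section \ref{SectionCorollary}.

\section{Sheaf quantization}\label{SectionQuantization}

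\subsection{Coefficients}
To avoid assumptions on the Maslov class and on orientations, we work over the
graded field
$$\K=\F[u,u^{-1}],\qquad |u|=1.$$
We write $\Sh(M)$ for the stable $\infty$-category of sheaves of $\K$-modules on a
manifold $M$, and $\Hom$ for morphism complexes. Equalities of morphisms are meant
in $H^0\Hom$. Multiplying by a power of $u$, we regard every homogeneous morphism
as having degree $0$. For a complex $V$ over $\F$ we have
$H^0(V\otimes\K)=\bigoplus_i H^i(V)$. A local system of complexes has \emph{finite
rank} if the total cohomology of its stalks is finite dimensional. It is taken
over $\F$ unless stated otherwise.

We refer to \cite{KS} for the microsupport $\Ms(F)\subset T^*M$, and to \cite{KL}
for the theory with general coefficients. For $\Lambda\subset S^*M$, the category
$\Sh_\Lambda(M)$ consists of the sheaves whose microsupport at infinity lies in
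$\Lambda$.

\subsection{Lipschitz sheaves}
Let $S=\R/\theta\Z$, and let $U$ be an open subset or a point of $N$. We use
coordinates $(x,t;\xi,\tau)$ on $T^*(U\times S)$, and $T_c$ denotes translation by
$c$ in $t$. Call $F\in\Sh(U\times S)$ \emph{Lipschitz} if
$$\Ms(F)\subset\{|\xi|\le\tau\}.$$
For such sheaves there are natural morphisms $\tau_c\co F\to T_cF$ for $c\ge0$, which
commute with translations and compose additively. The cone of $\tau_c$ is killed
by $\tau_{2c}$, see \cite{GS}. For example, $\tau_c$ is the restriction
$\K_{[0,\infty)}\to\K_{[c,\infty)}$ on the line. We write $F_x$ for the restriction
of $F$ to $\{x\}\times S$.

\begin{lemma}\label{LemmaInterleaving}
Let $U\subset N$ be a small geodesically convex open set, $x\in U$, and
$q\co U\times S\to S$ the projection. There is a constant $c$, depending only on $U$,
such that for every Lipschitz $F$ there are morphisms
$$F\to T_c\,q^*F_x\qquad\text{and}\qquad q^*F_x\to T_cF$$
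whose composites in both orders are $\tau_{2c}$.
\end{lemma}

\begin{proof}
Contracting along geodesics, choose $h\co U\times\R\to U$ with $h(\cdot,0)=x$,
$h(\cdot,1)=\mathrm{id}$ and $|\partial_sh|\le c$. The map $h\times\mathrm{id}_S$ is
non-characteristic for $F$, since $\tau>0$ on the nonzero part of $\Ms(F)$. Hence
$H=(h\times\mathrm{id})^*F$ has microsupport in $\{|\sigma|\le c\tau\}$, where $\sigma$
is dual to $s$. By the cut-off lemma \cite[5.2.3]{KS}, applied on the universal
cover of $S$, there are natural morphisms from $H$ to its translates by the vectors
$(s,t)$ with $t\ge c|s|$. They compose additively and extend the $\tau_t$.
Restrict the morphisms for $(1,c)$ and $(-1,c)$ to $s=1$ and $s=0$ respectively.
\end{proof}

\subsection{Doubling}
We will use three known results. In all of them $M$ is a closed analytic manifold,
$\Lambda\subset S^*M$ is a closed analytic Legendrian, and $\Lambda_c$ is its image under
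the time $c$ map of a Reeb flow.

First, there is a category $\mu\mathrm{sh}_\Lambda(\Lambda)$ of microsheaves along
$\Lambda$. It receives a microlocalization functor $m_\Lambda$ from sheaves whose
microsupport lies in $\Lambda$ near $\Lambda$, and $m_\Lambda$ commutes with tensoring by
local systems on $M$. Over $\F$ the microsheaves are local systems on $\Lambda$
twisted by the Maslov class \cite[Part 10]{Guillermou}, \cite{Jin}. Since
$\K[1]\cong\K$, the twisting is trivial over $\K$. So $\mu\mathrm{sh}_\Lambda(\Lambda)$ is
the category of local systems of $\K$-modules on $\Lambda$.

\begin{theorem}[Doubling; {\cite[Part 11]{Guillermou}, \cite[\S6]{NS}, \cite[\S4]{KL}}]
\label{TheoremDoubling}
For small $\epsilon>0$ the functor
$m_\Lambda\co\Sh_{\Lambda\cup\Lambda_\epsilon}(M)\to\mu\mathrm{sh}_\Lambda(\Lambda)$ has a fully
faithful left adjoint. It sends objects of finite rank to constructible sheaves
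with stalks of finite rank.
\end{theorem}

\begin{theorem}[Contact isotopies; {\cite{GKS}, \cite[\S3]{Kuo}}]\label{TheoremGKS}
A contact isotopy of $S^*M$ induces autoequivalences of $\Sh(M)$ which move
microsupports by the isotopy. They preserve finiteness of stalks for sheaves with
smooth Legendrian microsupport, and they commute with $m_\Lambda$ if the isotopy is
the identity near $\Lambda$.

A Reeb flow gives continuation morphisms $F'\to F'_c$ for $c\geq 0$. If the
microsupports at infinity of $F$ and $F'_c$ are disjoint for $0<c\le c_0$, then
$\Hom(F,F')\to\Hom(F,F'_{c_0})$ is an isomorphism.
\end{theorem}

\subsection{The sheaf of a rational Lagrangian}\label{SubsectionSheaf}
Suppose the periods of $\lambda|_L$ form the group $\theta\Z$, with $\theta>0$. Choose
$f\co L\to S$ with $df=-\lambda|_L$, and put $M=N\times S$. We pull back local systems
from $M$ to $L$ by $(p,f)$. Let $a\in H^1(S;\F)$ be the generator. It acts on every
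sheaf on $M$ or on $S$.

\begin{proposition}\label{PropositionSheaf}
There is a Lipschitz sheaf $G$ on $M$ with the following properties.
\begin{enumerate}
\item For local systems $E,E'$ of finite rank on $M$ there are isomorphisms
$$\Hom(G\otimes E,G\otimes E')\cong C^*(L;E^\vee\otimes E')\otimes\K,$$
natural in $E,E'$ and compatible with composition.
\item For $0\le c<\theta/2$, the map $\tau_c\co\Hom(G,G\otimes E)\to\Hom(G,T_c(G\otimes E))$
is an isomorphism.
\item The class $a$ acts as zero on $G_x$, for every $x\in N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lift $L$ to the Legendrian $\Lambda=\{(x,f(x,\xi);\xi,1):(x,\xi)\in L\}\subset S^*M$.
After a small Legendrian isotopy, $\Lambda$ is analytic \cite[Ch.~6]{CE}. This only moves
$L$ by a small Hamiltonian isotopy inside $DT^*N$. Choose a Reeb flow whose
Hamiltonian is $\tau$ near $\{|\xi|\le\tau\}$. Then $\Lambda_c=T_c\Lambda$, and on Lipschitz
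sheaves the continuation morphisms are the $\tau_c$. Since $L$ is embedded,
$\Lambda_c\cap\Lambda=\emptyset$ unless $c\in\theta\Z$.

Put $b=\theta/2$. Cutting off the Reeb flow gives a contact isotopy which is the
identity near $\Lambda$ and carries $\Lambda_\epsilon$ to $\Lambda_b$. By Theorem
\ref{TheoremGKS}, Theorem \ref{TheoremDoubling} remains true with $b$ in place of
$\epsilon$. Let $G$ be the image of the constant local system $\K$ under the left
adjoint. Then $G$ is constructible and Lipschitz, $m_\Lambda G=\K$, and $m_\Lambda$
induces isomorphisms
\begin{equation}\label{EqAdjunction}
\Hom(G,F)\cong C^*(\Lambda;m_\Lambda F)\qquad\text{for all }F\in\Sh_{\Lambda\cup\Lambda_b}(M).
\end{equation}
Taking $F=G\otimes E^\vee\otimes E'$ proves (1). For $0<c<\theta/2$ the set
$\Lambda\cup\Lambda_b$ is disjoint from its translate by $c$, so (2) follows from Theorem
\ref{TheoremGKS}.

For (3), consider $G_\infty=\colim_{c\to\infty}T_cG$. All $\tau_c$ are invertible on
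$G_\infty$, so it is locally constant along $S$. Being Lipschitz, it is then locally
constant on $M$. By \eqref{EqAdjunction}, the morphism $G\to G_\infty$ is zero.

Now $G_x$ is a constructible sheaf on a circle with microsupport in $\{\tau\ge0\}$.
Equivalently, it is a representation of a cyclically oriented quiver in
$\K$-modules of finite rank, whose arrows are given by the $\tau_c$ on stalks. Every
$\K$-module is free and the quiver has no relations, so this representation is
$V\otimes\K$ for a finite dimensional representation $V$ over $\F$. The vanishing of
$G\to G_\infty$ says that $V$ is nilpotent. A nilpotent representation of a cyclic
quiver is a direct sum of strings. Therefore $G_x$ is a direct sum of sheaves
$\rho_!\K_{[s,s')}$, where $\rho\co\R\to S$ is the universal cover. Since $\rho^*a=0$, the
projection formula shows that $a$ acts on these as zero.
\end{proof}

\section{The limiting local system}\label{SectionLimit}

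\subsection{Discarding bounded errors}
Fix numbers $\theta_j>2j$ and put $S_j=\R/\theta_j\Z$. For $U$ an open subset or a point
of $N$, consider the category of sequences $F=(F_j)$ of Lipschitz sheaves on
$U\times S_j$. Call $F$ \emph{negligible} if there is an $m$ such that $\tau_m$ vanishes
on $F_j$ for all $j\ge m$. Negligible sequences form a thick subcategory. Let
$\cD(U)$ be the Verdier quotient by it, and let $\cD=\cD(\mathrm{point})$. These are
$\K$-linear stable $\infty$-categories.

\begin{lemma}\label{LemmaHom}
$\displaystyle\Hom_{\cD(U)}(F,F')=\colim_{m\to\infty}\ \prod_{j\ge m}\Hom(F_j,T_mF'_j)$.
\end{lemma}

\begin{proof}
Let $F'_{(m)}$ be the sequence with terms $T_mF'_j$ for $j\geq m$ and $0$ for $j<m$.
The morphism $F'\to F'_{(m)}$ has negligible cone. By naturality of $\tau$, any
morphism from a negligible sequence to $F'_{(m)}$ becomes zero in $F'_{(m')}$ for
large $m'$. So the ind-object $(F'_{(m)})$ is the localization of $F'$.
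\end{proof}

\subsection{Lipschitz sequences are local systems}
For an $\infty$-category $\cC$, let $\Fun(N,\cC)$ be the category of local systems on $N$
with values in $\cC$, that is, of functors from the homotopy type of $N$ to $\cC$.

\begin{proposition}\label{PropositionLocal}
There is a fully faithful functor $\cD(N)\to\Fun(N,\cD)$ such that the local system
of $(F_j)$ has stalk $((F_j)_x)$ at $x$. It commutes with tensoring by local systems
of finite rank on $N$. If $E_j$ are local systems of finite rank on $N\times S_j$, then
the monodromy of $(F_j\otimes E_j)$ along a loop in $N$ is the tensor product of the
monodromy of $(F_j)$ with those of the $E_j$.
\end{proposition}

\begin{proof}
Let $U$ be a small convex open set. The functor $q^*\co\cD\to\cD(U)$ is fully faithful
by Lemma \ref{LemmaHom}, since $U$ is contractible. It is essentially surjective by
Lemma \ref{LemmaInterleaving}, since the constant $c$ there does not depend on $j$.
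Restriction to any point of $U$ is an inverse.

Cover $N$ by finitely many small convex sets. Let $P$ be the poset of those
collections $I$ whose intersection $U_I$ is nonempty, so that $|P|\simeq N$. For
sheaves on $N\times S_j$, the complex $\Hom$ is the limit over $P$ of the complexes
$\Hom$ over $U_I\times S_j$. This finite limit commutes with the products and the
filtered colimit in Lemma \ref{LemmaHom}. Hence
$$\cD(N)\longrightarrow\lim_{I\in P}\cD(U_I)\simeq\lim_{I\in P}\cD=\Fun(N,\cD)$$
is fully faithful. Over $U_I\times S_j$ every local system is pulled back from
$S_j$, and tensoring by local systems on the $S_j$ defines endofunctors of $\cD$ and
$\cD(U_I)$ which commute with $q^*$. This gives the last two statements.
\end{proof}

\subsection{The local system of a sequence of Lagrangians}\label{SubsectionG}
Let $L_j\subset DT^*N$ be closed connected Lagrangians with period groups $\theta_j\Z$.
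Let $f_j\co L_j\to S_j$ and $G_j$ be as in (\ref{SubsectionSheaf}), and let
$\cG\in\Fun(N,\cD)$ be the local system defined by $(G_j)$. For vector spaces $V_j$
write $\prod' V_j=\prod V_j/\bigoplus V_j$.

\begin{corollary}\label{CorollaryG}
For local systems $E$ of finite rank on $N$ there is a natural isomorphism
$$H^0\Hom(\cG,\cG\otimes E)\cong{\prod_j}'\ \bigoplus_iH^i(L_j;p^*E).$$
For $E=\F$ this is an isomorphism of rings. In particular $\cG\ne0$, and:
\begin{enumerate}
\item every endomorphism $\zeta$ of $\cG$ satisfies $(\zeta^2+\zeta)^{n+1}=0$;
\item every automorphism $\zeta$ of $\cG$ satisfies $\zeta^{2^n}=1$;
\item the endomorphism $\alpha$ corresponding to $(f_j^*a)$ vanishes on $\cG_x$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $j\ge m$ then $m<\theta_j/2$. So the formula follows from Lemma \ref{LemmaHom} and
Propositions \ref{PropositionSheaf} and \ref{PropositionLocal}. As $L_j$ is connected,
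each element of $H^*(L_j;\F)$ is $\nu$ or $1+\nu$ with $\nu^{n+1}=0$. This gives (1) and
(2). By naturality, $\alpha$ is the action of $a$ on the $G_j$, so (3) is Proposition
\ref{PropositionSheaf}(3).
\end{proof}

\section{Central elements of the loopspace homology}\label{SectionCentral}

\subsection{Reduced manifolds}
Write $H=H_*(\Omega N;\F)$, and write $H'=H_*(\Omega\widetilde N;\F)$ for the part coming
from contractible loops. We use the following result of F\'elix, Halperin, Lemaire
and Thomas.

\begin{theorem}[\cite{FHLT,FHT}]\label{TheoremFHT}
Let $Y$ be a simply connected space of finite Lusternik--Schnirelmann category. If
$H_*(\Omega Y;\F)$ has polynomial growth, then it is a finitely generated module over
a central polynomial subalgebra on finitely many generators of positive degree.
\end{theorem}

Under (A) this applies to $Y=\widetilde N$, whose category is at most $n$. In
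particular $H'$ is a finitely generated algebra which is finite in each degree, so
its group of graded automorphisms is finite. Call $N$ \emph{reduced} if it satisfies
(A) and $\pi_1(N)\cong\Z^k$ acts trivially on $H'$. Every $N$ satisfying (A) has a
reduced finite cover, and finite covers of reduced manifolds are reduced.

For the rest of this section $N$ is reduced. If $t_1,\dots,t_k$ is a basis of
$\pi_1(N)$, then $H=H'\otimes\F[t_1^{\pm1},\dots,t_k^{\pm1}]$ as an algebra. Put
$y_i=t_i-1$ for $i\le k$, and let $y_{k+1},\dots,y_r$ be the central generators from
Theorem \ref{TheoremFHT}. All the $y_i$ are central in $H$.

\subsection{Lifting central elements}
Let $\cC$ be a presentable stable $\K$-linear $\infty$-category. We will take $\cC$ to be
$\K$-modules, or the ind-completion of $\cD$ formed in a larger universe. Local systems
$X$ of complexes on $N\times N$ act on $\Fun(N,\cC)$ by convolution,
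$$(X\circ F)_x=\colim_{y\in N}\ X_{x,y}\otimes F_y.$$
The unit $\cU$ has as stalks the chains on the path spaces of $N$, and
$\End(\cU)=C^*(N;\cU|_\Delta)$ is the Hochschild complex of $C_*(\Omega N;\F)$. A class
$z\in H^*\End(\cU)$ gives a natural endomorphism of every $F$. On the stalk $F_x$ this is
the action of the element $\bar z\in H$ obtained by restricting $z$ to $x$.

\begin{lemma}\label{LemmaLift}
Let $e=2^n$. There are homogeneous classes $z_i\in H^*\End(\cU)$ with $\bar z_i=y_i^e$.
\end{lemma}

\begin{proof}
The skeleta of $N$ give a multiplicative spectral sequence converging to
$H^*\End(\cU)$. Since $\pi_1(N)$ acts trivially on $H$ by conjugation, it has
$E_2=H^*(N;\F)\otimes H$. The element $y_i$ is central in $E_2$, so each of its powers
is central on any page which it reaches. A central $y$ has
$d(y^2)=y\,dy+dy\,y=0$. Only $d_2,\dots,d_n$ can be nonzero, so $y_i^e$ survives.
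\end{proof}

Note that $\bar z_i=t_i^e-1$ for $i\le k$. The algebra $H$ is a finitely generated module
over the commutative Noetherian ring
$$Z=\F[\bar z_1,\dots,\bar z_r,t_1^{-e},\dots,t_k^{-e}].$$

\subsection{Algebraic local systems}
We use powers of $u$ to make the $z_i$ act in degree $0$. Call $F\in\Fun(N,\cC)$
\emph{algebraic} if for each $i$ some nonzero polynomial in $z_i$ over $\F$ acts on $F$ as
zero. Call it \emph{nilpotent} if each $z_i$ acts nilpotently. By naturality, if
$g(z_i)$ and $g'(z_i)$ kill two terms of an exact triangle then their product kills
the third. So both conditions define thick subcategories.

\begin{lemma}\label{LemmaKoszul}
\textnormal{(1)} An algebraic $F$ lies in the thick subcategory generated by the objects
$E\otimes_\K Y$, where $E$ is a local system of $\K$-modules of finite rank and $Y\in\cC$.

\textnormal{(2)} A nilpotent $F$ lies in the thick subcategory generated by the constant
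local systems.
\end{lemma}

\begin{proof}
Suppose $g_i(z_i)$ kills $F$. Let $X_i$ be the cone of $g_i(z_i)$ on $\cU\otimes\K$, and
put $X=X_1\circ\cdots\circ X_r$. Then $X_i\circ F\cong F\oplus F[1]$, so $F$ is a summand
of $X\circ F$. Since $N$ is a finite complex, $X\circ F$ is obtained by finitely many
cones from the objects $X_{\cdot,y}\otimes F_y$.

The local system $X_{\cdot,y}$ is obtained from $\cU_{\cdot,y}\otimes\K$ by taking cones
of the $g_i(z_i)$ one after another. Hence $H^0(X_{x,y})$ is a finitely generated
$Z$-module. The square of $g_i(z_i)$ kills any cone of $g_i(z_i)$, so a power of
$g_i(\bar z_i)$ kills this module. A quotient of $Z$ in which each $\bar z_i$ satisfies a
nonzero polynomial is finite dimensional. So $X_{\cdot,y}$ has finite rank, which
proves (1).

For (2) take $g_i(z_i)=z_i^m$. These classes are homogeneous, so $X_{\cdot,y}=E\otimes\K$
where $E$ is a $\Z$-graded local system of finite rank over $\F$. The elements
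$(t_i-1)^e$ act nilpotently on the cohomology of $E$. Thus the Postnikov filtration of
$E$ can be refined to a finite filtration whose quotients are shifts of the constant
system $\F$.
\end{proof}

\subsection{Detecting endomorphisms at a point}
Fix $x\in N$ and let $\iota\co\{x\}\to N$ be the inclusion. Let $I=\iota_*\F$ be the
coinduced local system, whose stalks are the cochains on the spaces of paths to $x$.
It comes with a unit $\F\to I$, and $C^*(N;I)=\F$.

\begin{proposition}\label{PropositionDetect}
Let $F\in\Fun(N,\cC)$ be algebraic, and let $\alpha$ be an endomorphism of $F$ which
vanishes on $F_x$. Then the unit factors as $\F\xrightarrow{\eta}E\to I$, with $E$ of
finite rank, in such a way that $(1\otimes\eta)\circ\alpha=0$ in $H^0\Hom(F,F\otimes E)$.
\end{proposition}

\begin{proof}
Let $\cR$ be the local system of $\K$-modules with stalks $\End(F_y)$. For $E$ of finite
rank, $\Hom(F,F\otimes E)=C^*(N;\cR\otimes E)$. Call $E$ \emph{unipotent} if it lies in the
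thick subcategory generated by $\F$.

\medskip
\textbf{Claim 1.} \emph{$\cR$ is algebraic.}

By Lemma \ref{LemmaKoszul}(1), $\cR$ lies in the thick subcategory generated by local
systems $E^\vee\otimes_\K E'\otimes_\K\Hom(Y,Y')$ with $E,E'$ of finite rank. The algebra
$H^0\End(E^\vee\otimes_\K E')$ is finite dimensional over $\F$, so these are algebraic.

\medskip
\textbf{Claim 2.} \emph{There is a splitting $\cR=\cR_0\oplus\cR_1$, where $\cR_0$ is
nilpotent and $C^*(N;\cR_1\otimes E)=0$ for all unipotent $E$.}

Factor a polynomial in $z_i$ which kills $\cR$ as a power of $z_i$ times a polynomial
prime to $z_i$. The Chinese remainder theorem gives an idempotent of $\cR$, and the
idempotents for different $i$ commute. They split $\cR$ into a nilpotent summand $\cR_0$
and finitely many summands, on each of which some $z_i$ is invertible.

On the constant system $\F$, the class $z_i$ acts by an element of $H^*(N;\F)$. For $i>k$
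this has negative degree, and for $i\le k$ it is the augmentation of $t_i^e-1$. So it is
zero in both cases. By naturality, there are no nonzero morphisms of any degree from $\F$
to a local system on which $z_i$ is invertible. The same then holds for morphisms from
$E^\vee$, and the claim follows.

\medskip
Since $N$ is a finite complex, $\F$ is a compact object among local systems. Let
$E_\infty\to I$ be the colocalization of $I$ onto the localizing subcategory which $\F$
generates. Thus $E_\infty$ is a filtered colimit of unipotent local systems $E_\nu$, and
$C^*(N;E_\infty)\to C^*(N;I)=\F$ is an isomorphism. In particular the unit lifts to
$\F\to E_\infty$. For each local system $W$ we obtain natural maps
$$C^*(N;W)\longrightarrow C^*(N;W\otimes E_\infty)\xrightarrow{\ \kappa_W\ }W_x$$
whose composite is restriction to $x$.

\medskip
\textbf{Claim 3.} \emph{$\kappa_\cR$ is injective on cohomology.}

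The functor $C^*(N;\cdot)$ commutes with colimits. So $\kappa_W$ is an isomorphism for
constant $W$, and hence for $W=\cR_0$ by Lemma \ref{LemmaKoszul}(2). For the same reason
$C^*(N;\cR_1\otimes E_\infty)=0$, by Claim 2.

\medskip
Since $\alpha$ restricts to zero at $x$, Claim 3 shows that it maps to zero in
$$H^0(N;\cR\otimes E_\infty)=\colim_\nu H^0(N;\cR\otimes E_\nu).$$
Take $E=E_\nu$ with $\nu$ large enough that $\F\to E_\infty$ factors through $E_\nu$ and
$\alpha$ maps to zero in $H^0(N;\cR\otimes E_\nu)$.
\end{proof}

\section{Proof of the Main Theorem}\label{SectionTheorem}

In (\ref{SubsectionFibre}) and (\ref{SubsectionMonodromy}), $N$ is reduced and
$L_j\subset DT^*N$ are closed connected Lagrangians with period groups $\theta_j\Z$, where
$\theta_j>2j$. We keep the notation of (\ref{SubsectionG}). Let
$$\Gamma_j\subset\pi_1(N\times S_j)=\Z^k\times\Z$$
be the image of $\pi_1(L_j)$ under $(p,f_j)$. It surjects onto the factor $\Z$.

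\subsection{Loops which are contractible in the base}\label{SubsectionFibre}

\begin{proposition}\label{PropositionEven}
For all large $j$, if $(0,d)\in\Gamma_j$ then $d$ is even.
\end{proposition}

\begin{proof}
By Corollary \ref{CorollaryG}(1) the local system $\cG$ is algebraic, and by
Corollary \ref{CorollaryG}(3) the endomorphism $\alpha$ vanishes on $\cG_x$. Let
$\F\to E\to I$ be given by Proposition \ref{PropositionDetect}. By the formula in
Corollary \ref{CorollaryG}, for all large $j$ the class $f_j^*a$ maps to zero in
$H^1(L_j;p^*E)$. It therefore maps to zero in
$$H^1(L_j;p^*I)=H^1(\Phi_j;\F),$$
where $\Phi_j$ is the homotopy fibre of $p\co L_j\to N$. A loop in $L_j$ with image
$(0,d)$ is contractible in $N$, so it lifts to a loop in $\Phi_j$. The value of $f_j^*a$
on it is $d$ mod $2$.
\end{proof}

If $N$ is simply connected, this already contradicts the surjectivity of $\Gamma_j\to\Z$.

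\subsection{Loops of period zero}\label{SubsectionMonodromy}

\begin{proposition}\label{PropositionZero}
Let $m=4^n$. For all large $j$, the group $\Gamma_j$ contains $m\Z^k\times0$.
\end{proposition}

\begin{proof}
Suppose that for some $i\le k$ and infinitely many $j$ we have $(t_i^m,0)\notin\Gamma_j$.
Passing to a subsequence, we may assume that this holds for all $j$.

The endomorphism $1+z_i$ of $\cG$ acts on stalks as the monodromy along $t_i^e$, so it is
an automorphism. By Corollary \ref{CorollaryG}(2) its $e$-th power is the identity.
Since $e^2=m$, the monodromy of $\cG$ along $t_i^m$ is the identity of $\cG_x$.

Choose a finite quotient $A_j$ of $(\Z^k\times\Z)/\Gamma_j$ in which $(t_i^m,0)$ is
nontrivial. Let $E_j$ be the associated local system on $N\times S_j$ with stalk
$\F[A_j]$. Its monodromy along $t_i^m$ is multiplication by an element $g_j\ne1$ of
$A_j$. As $A_j$ is abelian, $g_j$ acts on $E_j$ as an automorphism of local systems.

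The pull-back of $E_j$ to $L_j$ is constant. Consider its section $1\in A_j$, and the
section of its dual which takes the coefficient of $1$. By Proposition
\ref{PropositionSheaf}(1) these give morphisms
$$G_j\xrightarrow{\ s_j\ }G_j\otimes E_j\xrightarrow{\ r_j\ }G_j
\qquad\text{with}\qquad r_js_j=1,\quad r_j(1\otimes g_j)s_j=0.$$
The sequences $s=(s_j)$, $r=(r_j)$ and $g=(g_j)$ define morphisms in $\Fun(N,\cD)$. By
Proposition \ref{PropositionLocal}, the monodromy of $(G_j\otimes E_j)$ along $t_i^m$ is
$1\otimes g$. Since $s$ commutes with monodromy, $(1\otimes g)s_x=s_x$. Hence on $\cG_x$,
$$1=r_xs_x=r_x(1\otimes g)s_x=0.$$
So $\cG_x=0$. As $N$ is connected this means $\cG=0$, contradicting Corollary
\ref{CorollaryG}.
\end{proof}

\subsection{Proof of part (1)}
Suppose that no constant works. Then there are closed connected Lagrangians
$L_j\subset DT^*N$ with period groups $\theta_j\Z$, where $\theta_j>2j$. Lifting $L_j$ to a
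finite cover of $N$ and taking a component replaces its period group by a subgroup of
finite index. So we may assume that $N$ is reduced.

Let $N'\to N$ be the cover with fundamental group $m\Z^k$, where $m=4^n$. Let
$L'_j\subset DT^*N'$ be a component of the preimage of $L_j$. The image of $\pi_1(L'_j)$
in $\Z^k\times\Z$ is $\Gamma_j\cap(m\Z^k\times\Z)$, which has finite index in $\Gamma_j$. By
Proposition \ref{PropositionZero}, for large $j$ this group is $m\Z^k\times d_j\Z$ for some
$d_j\ge1$. Thus $L'_j$ has period group $d_j\theta_j\Z$, and it contains a loop which is
contractible in $N'$ and whose period generates this group. This contradicts Proposition
\ref{PropositionEven}, applied to the reduced manifold $N'$ and the sequence $L'_j$.
\qed

\subsection{Proof of part (2)}
First assume that $N$ is reduced, and let $C_0>0$ be the constant from part (1). Choose closed
$1$-forms $\beta_1,\dots,\beta_k$ on $N$ dual to $t_1,\dots,t_k$. Put $B=\sum\sup|\beta_i|$,
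choose a positive integer $Q\ge2C_0B$, and put $C=2C_0Q^k$.

Let $K$ be the kernel of $p_*\co\pi_1(L)\to\Z^k$, and regard $\lambda$ as a homomorphism
$\pi_1(L)\to\R$. The areas of the discs with boundary on $L$ form the group $\lambda(K)$.
If none lies in $(0,C]$, then either $\lambda(K)=0$ or $\lambda(K)=\theta\Z$ with $\theta>C$.

Suppose the second case holds. Then $\lambda$ mod $\theta$ descends to a homomorphism from
the subgroup $p_*\pi_1(L)\subset\Z^k$ to $\R/\theta\Z$. This extends to $\Z^k$, because the
circle is divisible. So there is a vector $\chi\in\R^k$ such that
$\lambda-p^*\sum\chi_i\beta_i$ has periods in $\theta\Z$. By Dirichlet's theorem there are an
integer $1\le q\le Q^k$ and a vector $v\in\Z^k$ with
$$|\chi_i-\theta'v_i|\le\theta'/Q\quad\text{for all }i,\qquad\text{where }\theta'=\theta/q.$$
Let $L'$ be the translate of $L$ by the closed form $-\sum(\chi_i-\theta'v_i)\beta_i$. Its
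periods lie in $\theta'\Z$. It is not exact, as its periods on $K$ are those of $L$. It lies
in the disc bundle of radius $1+B\theta'/Q$. Rescaling the fibres and applying part (1), we get
$$\theta'\le C_0(1+B\theta'/Q)\le C_0+\theta'/2.$$
So $\theta=q\theta'\le2C_0Q^k=C$, which is a contradiction.

Therefore $\lambda(K)=0$. Then $\lambda$ descends to $p_*\pi_1(L)$ and extends to a
homomorphism $\Z^k\to\R$. So $L$ is the translate of an exact Lagrangian by a closed
$1$-form, and $p$ is a homotopy equivalence by \cite{Abouzaid,Kragh}.

For general $N$, let $N_1\to N$ be a reduced finite cover and let $L_1\subset DT^*N_1$ be a
component of the preimage of $L$. Discs on $L_1$ project to discs on $L$ with the same area.
Using the constant of $N_1$, we find that $L_1\to N_1$ is a homotopy equivalence. This gives
the statements about $\pi_m$ for $m\ge2$ and about the index. It also gives injectivity on
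$\pi_1$, since every loop in $L$ which is contractible in $N$ lifts to $L_1$. Finally, if
$\pi_1(N)$ is abelian then $\lambda\co\pi_1(L)\to\R$ extends to $\pi_1(N)$, and we conclude as
in the previous paragraph. \qed

\section{Proof of the Corollary}\label{SectionCorollary}

Fix a metric on $L$, and let $C$ be the constant of the Main Theorem for the base $L$. Let
$W$ be a Weinstein neighbourhood identified with the disc bundle of radius $\rho$. By
rescaling, the Main Theorem holds in $W$ with constant $\rho C$. Put $L'=\varphi(L)\subset W$.

Every disc in $T^*L$ with boundary on $L'$ can be homotoped into $W$ relative to its
boundary. So its area lies in $\omega(\pi_2(X,L'))=\omega(\pi_2(X,L))$. This group is discrete,
so for small $\rho$ it contains no number in $(0,\rho C]$. Part (2) of the Main Theorem shows
that $L'\to L$ lifts to a homotopy equivalence onto a finite cover of $L$.

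Now suppose that $\omega(H_2(X,L;\Z))\subset\theta\Z$ with $\theta>0$, and that
$H_1(L;\R)\to H_1(X;\R)$ is zero. Choose $d\geq 1$ which kills the image of $H_1(L;\Z)$ in
$H_1(X;\Z)$. Let $\gamma$ be a loop in $L'$. It is joined to its projection $p\gamma\subset L$
by a cylinder in $W$ of area $\int_\gamma\lambda$. The cycles $d\cdot\gamma$ and $d\cdot p\gamma$
bound $2$-chains in $X$. These represent classes in $H_2(X,L')$ and $H_2(X,L)$, so their areas
lie in $\theta\Z$. Together with $d$ times the cylinder they form a $2$-cycle, whose area also
lies in $\theta\Z$. Hence all periods of $\lambda|_{L'}$ lie in $(\theta/d)\Z$.

If $\rho C<\theta/d$, part (1) of the Main Theorem shows that $L'$ is exact in $W$. It then
meets the zero section $L$, by Gromov's theorem \cite{Gromov}. \qed

\end{document}
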